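\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\bD}{\mathbb D}
\newcommand{\bP}{\mathbb P}
\newcommand{\Ga}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\vep}{\varepsilon}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fm}{\mathfrak m}
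\newcommand{\sF}{\mathscr F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\bt}{\mathbf t}
\newcommand{\sa}{\mathsf a}
\newcommand{\sC}{\mathsf c}
\newcommand{\sh}{\mathsf h}
\newcommand{\sq}{\mathsf q}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Length Sets in All Dimensions]{On Length Sets of Cusped Subarithmetic Hyperbolic Manifolds in All Dimensions}
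\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a non-elementary subgroup of an arithmetic lattice in $\Spin(n,1)$ with a cusp of full rank, however thin, has $100\%$ of the lengths of its congruence closure. This establishes the Asymptotic Length-Saturation Conjecture of Kontorovich and Zhang for fully cusped covers of Bianchi orbifolds, and its analogue in every higher dimension.
\end{abstract}
\maketitle

\section{Introduction}

The length set $\cL(\Ga)$ of a discrete group $\Ga$ acting on $\bH^n$ is the set of translation lengths of its loxodromic elements. It records which numbers occur as lengths of closed geodesics on $\Ga\backslash\bH^n$, and forgets how often. Kontorovich and Zhang \cite{KZ} conjectured that, if $\Ga$ lies in an arithmetic group and grows quickly enough, then this set is governed by congruences, up to density zero. They proved this for Zariski dense subgroups of $\SL_2(\Z)$ containing a parabolic. Our purpose is to prove the corresponding theorem in all dimensions.

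Throughout, $V$ is an isotropic rational quadratic space of signature $(n,1)$ with $n\ge2$, $G=\Spin(V)$, and $\Lambda<G(\Q)$ is an arithmetic subgroup. Up to finite covers, this accounts for all noncompact arithmetic hyperbolic manifolds. We study subgroups $\Ga<\Lambda$, typically of infinite index, and write $\delta$ for the critical exponent of $\Ga$. Three examples show what can be expected.

\medskip\noindent
{\bf Example 1:} For $n=3$, take $\Lambda=\SL_2(\cO_K)$ with $K$ imaginary quadratic. Let $\Ga$ be generated by the upper and lower unipotent matrices that are congruent to the identity modulo a large integer. This group is thin, and $\delta$ is only slightly larger than $1$. Geodesics of length at most $\ell$ have about $e^\ell$ possible traces, and $\Ga$ has about $e^{\delta\ell}$ such geodesics. So there are barely enough of them to go around.

\medskip\noindent
{\bf Example 2:} For $n=4$, one trace no longer determines the length. The characteristic polynomial of $g$ on $V$ is $(z-1)z^2P(z+z^{-1})$, where $P$ is a monic quadratic with two coefficients of size $e^\ell$. These are not free, since $P(-2)$ is a fixed multiple of the square of the spin character. So there are only $O(e^{3\ell/2})$ possible lengths, and to realize one of them we must solve two equations in $\Ga$ simultaneously. In general there are $\lceil n/2\rceil$ equations and $O(e^{(n-1)\ell/2})$ possible lengths.

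\medskip\noindent
{\bf Example 3:} Combine a sparse group of translations of rank $k\le n-2$ with high powers of a few loxodromic elements of $\Lambda$. By ping-pong, one obtains Zariski dense, geometrically finite groups with $\delta$ as close to $k/2$ as desired. They have $O(e^{\delta\ell})$ closed geodesics of length at most $\ell$ (see \cite{Roblin}), and so miss almost every possible length.

\medskip
We now describe the general case. Set
$$
d=n-1,\qquad r=\lceil n/2\rceil,\qquad
E=\begin{cases}\{-2\},& n\text{ even},\\ \{-2,2\},& n\text{ odd},\end{cases}\qquad b=|E|,\qquad m=r-b,
$$
so that $d=2m+b$. For $g\in G$, define $P_g(\omega)=\omega^r+t_1\omega^{r-1}+\cdots+t_r$ by
$$
\det(z-g\,|\,V)=(z-1)^{2-b}z^rP_g(z+z^{-1}).
$$
Let $s_{-2}(g)$ be the scalar coefficient of $g$ in the Clifford algebra and, for odd $n$, let $s_2(g)$ be its top degree coefficient. These are class functions, which we rescale to be integral on $\Lambda$. On a maximal torus they are proportional to $\prod\cos(\vartheta_i/2)$ and $\prod\sin(\vartheta_i/2)$, whence
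$$
P_g(\tau)=\mu_\tau s_\tau(g)^2\qquad(\tau\in E)
$$
with constants $\mu_\tau\in\Q^\times$. The role of the trace is played by
$$
\chi(g):=\big(t_1,\dots,t_m,(s_\tau)_{\tau\in E}\big),\qquad \chi(\Lambda)\subset\Z^m\times\Z^b=\Z^r.
$$
This is Steinberg's map \cite{Steinberg}, and for $n\le3$ it is the usual trace on $\SL_2$. Each $\bt=(t,s)\in\R^r$ determines a monic polynomial $P_\bt$ of degree $r$, in such a way that $P_{\chi(g)}=P_g$. There are three obstructions to $\chi(\Ga)$ being large.

{\bf Obstruction 1:} A loxodromic element of length at most $\ell$ has $\chi(g)\in\Omega_X$, where $X=2\cosh\ell$ and
$$
\Omega_X:=\{\bt\in\R^r: P_\bt\text{ has one root in }(2,X]\text{ and }r-1\text{ roots in }[-2,2]\}.
$$

{\bf Obstruction 2:} The region $\Omega_X$ contains about $X^{d/2}$ integer points. As in Example 3, a group with $\delta<d/2$ may have too few conjugacy classes to fill it.

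{\bf Obstruction 3:} Let $\widehat\Ga$ be the closure of $\Ga$ in $G(\mathbb A_f)$. Every value of $\chi$ on $\Ga$ is {\bf admissible}, meaning that it lies in $\chi(\widehat\Ga)$. This condition cannot distinguish $\Ga$ from its congruence closure $\Ga^c:=G(\Q)\cap\widehat\Ga$. If $\Ga$ is Zariski dense, then $\widehat\Ga$ is open by strong approximation \cite[Theorem 5.4]{Nori}, and so $\Ga^c$ is a lattice.

\begin{Def}
A Zariski dense subgroup $\Ga<\Lambda$ {\bf asymptotically length-saturates} if $\#(\cL(\Ga)\cap[0,\ell])\sim\#(\cL(\Ga^c)\cap[0,\ell])$ as $\ell\to\infty$.
\end{Def}

The conjecture of \cite{KZ} is phrased in terms of a single trace. Its natural formulation in our setting is as follows.

\begin{conj}\label{conj}
Every Zariski dense $\Ga<\Lambda$ with $\delta>(n-1)/2$ asymptotically length-saturates.
\end{conj}

We say that $\Ga$ has a {\bf full cusp} if it contains a unipotent subgroup isomorphic to $\Z^{n-1}$. A non-elementary group with a full cusp is Zariski dense, and has $\delta>(n-1)/2$ by Beardon's argument \cite{Beardon}. Our main result is the conjecture for all such groups.

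\begin{thm}\label{thm:main1}
For every $n\ge2$, every non-elementary subgroup $\Ga<\Lambda$ with a full cusp asymptotically length-saturates. More precisely, there is a constant $\kappa>0$ such that
$$
\#(\cL(\Ga)\cap[0,\ell])\ \sim\ \#(\cL(\Ga^c)\cap[0,\ell])\ \sim\ \kappa\, e^{(n-1)\ell/2}.
$$
\end{thm}

\begin{rmk}
Finite generation is not assumed, and $\delta$ may be arbitrarily close to the threshold $(n-1)/2$. By Example 3, the rank of the cusp cannot be lowered.
\end{rmk}

\begin{rmk}
The case $n=2$ is due to Kontorovich--Zhang \cite{KZ}. For $n\ge3$, the earlier work on length sets that we know of concerns lattices. Marklof \cite{Marklof} counted lengths of arithmetic $3$-orbifolds. In higher dimensions, lengths are logarithms of Salem numbers \cite{ERT}, and upper bounds for the size of the length set were derived from this in \cite{BLMT,Greb,CMRT}. The density-one theorems for thin Kleinian groups in \cite{BK,FSZ} concern curvatures of circles, where there is one equation to solve.
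\end{rmk}

\begin{rmk}
Unlike \cite{KZ}, we obtain no rate of convergence. We also do not prove Conjecture \ref{conj} for groups without a full cusp.
\end{rmk}

\subsection{Methods}\

Theorem \ref{thm:main1} is proved together with the following local-global statement. For $n=3$, it says that almost every admissible element of $\cO_K$ is a trace of $\Ga$.

\begin{thm}\label{thm:main2}
Let $\Ga<\Lambda$ be non-elementary with a full cusp. Then there is a constant $\kappa'>0$ such that, as $X\to\infty$,
$$
\#(\chi(\Ga)\cap\Omega_X)\ \sim\ \#\{\bt\in\Z^r\cap\Omega_X:\bt\text{ is admissible}\}\ \sim\ \kappa' X^{d/2}.
$$
\end{thm}

Let $u(x)$ denote the translations at the cusp. As in \cite{KZ}, these supply almost all of the elements that we use: we consider $\chi(\g u(x))$, where $x$ is large and $\g$ runs over an ensemble of elements of norm $T$, a small power of $X$. The first observation is that the system $\chi(\g u(x))=\bt$ collapses to the representation of one number by a {\it binary} quadratic form, over a totally real field $F_\g$ of degree $m$ which varies with $\g$. We then show that different $\g$ give nearly independent sets of values. Pair correlations in a family of binary forms over $\Q$ were used for Apollonian packings by Bourgain--Fuchs \cite{BF}, following Sarnak \cite{Sarnak}.

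For $n\ge4$, the correlation of $\g$ with $\g'$ counts the solutions to $m$ quadratic equations in $4m+b$ variables, and involves two unrelated number fields. With $4m$ variables, the circle method would just fail. An extra variable provides cancellation in only one of the $m$ directions on the torus. We show that this is enough, because the large values of a theta function over $F_\g$ cannot concentrate near a rational hyperplane. The direction disappears when $\g$ and $\g'$ have the same rotation angles. Such pairs are the analogue of the case $c=c'$ in \cite{KZ}, and we dispose of them by counting self-dual lattices. For $n\le3$ we have $m=0$, and a short direct argument applies.

The proof in \cite{KZ} relies on uniform spectral gaps \cite{BGS,BV} and on counting in infinite volume. We need neither. Our ensemble is itself built from parabolics, so its distribution modulo primes is controlled by elementary algebraic geometry.

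\subsection*{Outline}\

In \S\ref{sec:prelim}, we compute $\chi$ on unipotent cosets, construct the ensemble, and reduce both theorems to a second moment bound. The ingredients for this bound are prepared in \S\ref{sec:majTech} and \S\ref{sec:minTech}. The major arcs are treated in \S\ref{sec:major}, and the proof is completed in \S\ref{sec:minor}.

\subsection*{Notation}\

We write $e(x)=e^{2\pi ix}$, $\dv$ for the number of divisors, $N\fq$ for the norm of an ideal, and $\dot\Phi$ for a derivative. For real $x$, $\|x\|$ is the distance to $\Z$. The letter $C$ denotes constants depending only on $\Ga$, $\Lambda$, and the point $\bt^0$ in Proposition \ref{prop:box}. In particular, $C$ is independent of the parameter $W$ there. Constants implied by $\ll$ and $O(\cdot)$ may depend on everything that is fixed before $X\to\infty$, including an arbitrarily small $\vep>0$. The exponent in $T^{O(1)}$ depends only on $n$.

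\section{Preliminaries}\label{sec:prelim}

\subsection{Coordinates at the Cusp}\

Let $\fe\in V$ be an isotropic vector representing the cusp, and choose $h\in\Ga$ that moves the cusp. Let $\fe'$ be the multiple of $h\fe$ with $\ip{\fe,\fe'}=-1$. The space $V_0=\{\fe,\fe'\}^\perp$ is positive definite of dimension $d$. For $x\in V_0$, let $u(x)\in G$ be the unipotent element acting by
$$
\fe\mapsto\fe,\qquad v\mapsto v+\ip{v,x}\fe\quad(v\in V_0),\qquad \fe'\mapsto\fe'+x+\tfrac12|x|^2\fe.
$$
We identify $\partial\bH^n$ with $(V_0\otimes\R)\cup\{\infty\}$, so that $u(x)$ is translation by $x$ and $h\infty=0$. Fix a lattice $L\subset V_0$ with $u(L)\subset\Ga$, and put $\bar u(x)=hu(x)h^{-1}$. The images of $u$ and $\bar u$ generate the algebraic group $G$. Thus $\Ga$ is Zariski dense, and $\widehat\Ga$ is open. Also fix a $\Lambda$-stable lattice $\cV\subset V$ containing $\fe$.

For $g\in G$, set
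$$
f_g(x):=\chi(gu(x)),\qquad c=c(g):=-\ip{g\fe,\fe}.
$$
Since $u(x)$ is an affine function of $x$ in the Clifford algebra, the $s$-coordinates of $f_g$ are affine functions of $x$. If $c\ne0$, then in $\SO(V)$ we have the Bruhat decomposition
$$
g=u(x_1)\,g_{c,k}\,u(x_2),\qquad g_{c,k}:\ \fe\mapsto c\fe',\quad \fe'\mapsto c^{-1}\fe,\quad v\mapsto kv.
$$
Here the {\it rotation part} $k=k(g)\in \mathrm O(V_0)$ has determinant $-1$, and $ck$, $cx_1$, $cx_2$ are polynomials in $g$. For real $g$, we have $c>0$. Define monic polynomials $\phi=\phi_g$ and $\Phi=\Phi_g$, of degrees $m$ and $r$, by
$$
\det(z-k)=z^m\phi(z+z^{-1})\prod_{\tau\in E}(z-\tau/2),\qquad \Phi(\omega)=\phi(\omega)\prod_{\tau\in E}(\omega-\tau).
$$
Let $D(g)$ be the discriminant of $\det(z-k)$, multiplied by a fixed power of $c$ large enough that $D/c$ is a polynomial on $G$. Likewise, let $\Res(g,g')$ be the resultant of $\phi_g$ and $\phi_{g'}$, cleared of denominators by a power of $c(g)c(g')$. Neither vanishes identically. If $D\neq0$, then $\Phi$ is separable.

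\begin{lem}\label{lem:formula}
Let $D(\g)\ne0$, let $c,k,x_1,x_2,\Phi$ be attached to $\g$, and let $g=\g u(x)$. Decompose $\tilde x:=x+x_1+x_2$ as $\sum_{\Phi(\tau)=0}\tilde x_\tau$ along the eigenspaces of $k+k^{-1}$. Then
\begin{equation}\label{eq:resolvent}
\ip{(z-g)^{-1}\fe,\fe}=-c\,\frac{\det(z-k)}{\det(z-g)},
\end{equation}
and, for each root $\tau$ of $\Phi$,
\begin{equation}\label{eq:Ptau}
P_g(\tau)=-\tfrac c2\,\dot\Phi(\tau)\,|\tilde x_\tau|^2.
\end{equation}
\end{lem}

\begin{proof}
Conjugating by $u(x_1)$, which fixes $\fe$, we may assume that $g=g_{c,k}u(\tilde x)$. That is,
\begin{equation}\label{eq:gacts}
g\fe=c\fe',\qquad gv=kv+c\ip{v,\tilde x}\fe',\qquad g\fe'=c^{-1}\fe+k\tilde x+\tfrac c2|\tilde x|^2\fe'.
\end{equation}
Eliminating the $V_0$ block from $z-g$ gives \eqref{eq:resolvent}, together with
$$
\det(z-g)=\det(z-k)\Big(z^2-1-\tfrac{cz}2\ip{(z+k)(z-k)^{-1}\tilde x,\tilde x}\Big).
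$$
With $\omega=z+z^{-1}$, the symmetric part of $(z+k)(z-k)^{-1}$ is $(z-z^{-1})(\omega-k-k^{-1})^{-1}$. Hence
$$
P_g(\omega)=\Phi(\omega)\Big(1-\frac c2\sum_\tau\frac{|\tilde x_\tau|^2}{\omega-\tau}\Big),
$$
which gives \eqref{eq:Ptau}.
\end{proof}

Suppose now that $\g\in\Ga$, $D(\g)\neq0$, $m\ge1$, and $\phi_\g$ is irreducible. Then $F=F_\g=\Q(\theta)$, where $\phi_\g(\theta)=0$, is totally real. The space $V_0$ is the orthogonal sum of $b$ rational lines and a two-dimensional $F$-vector space, on which $\theta$ acts as $k+k^{-1}$. The latter carries a nondegenerate binary form $\sq$ over $F$, defined by $\Tr(a\sq(\xi))=\ip{a\xi,\xi}$ for $a\in F$. Let $\xi$ be the component of $\tilde x$ in this space. By \eqref{eq:Ptau}, the $s_\tau$ are linear coordinates for the other components of $\tilde x$. By Lagrange interpolation, $f_\g(x)=(t,s)$ satisfies
\begin{equation}\label{eq:structure}
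t=A_\g\,\sq(\xi)+\sum_{\tau\in E}v_{\g,\tau}s_\tau^2+[\Phi],\qquad
v_{\g,\tau}:=\left[\frac{\mu_\tau\Phi(\omega)}{(\omega-\tau)\dot\Phi(\tau)}\right].
\end{equation}
Here $[\,\cdot\,]$ is the vector of coefficients of $\omega^{r-1},\dots,\omega^{r-m}$, and $A_\g:F\to\Q^m$ is the linear isomorphism determined by
$$
A_\g^{-1}[P]=-\frac{2P(\theta)}{c\,\dot\Phi(\theta)}\qquad\text{for $P$ of degree less than $r$ vanishing on $E$.}
$$
Given a second such element $\g'$, we put $v:=v_{\g,-2}-v_{\g',-2}$, and find that
\begin{equation}\label{eq:upsilon}
\upsilon:=A_\g^{-1}v=\frac{2\mu_{-2}\,\Phi_{\g'}(\theta)}{c\,\dot\Phi_\g(\theta)\,(\theta+2)\,\dot\Phi_{\g'}(-2)}.
\end{equation}
In particular, $v\ne0$ whenever $\phi_\g\ne\phi_{\g'}$.

\subsection{Genericity Conditions}\label{sec:generic}\

Let $\Gr(g)=(\ip{g^i\fe,g^{i'}\fe})_{0\le i,i'\le n}$. We use two Zariski open subsets of $G$:
\begin{align*}
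G^\circ&:=\{g: f_g\text{ is a submersion at }0,\ \operatorname{rank}\Gr(g)\ge n\},\\
G^\flat&:=\{g\in G^\circ: c(g)\det\Gr(g)\ne0\}.
\end{align*}
They are nonempty. Indeed, $f_g$ is generically a submersion by \eqref{eq:Ptau}, and any element with distinct eigenvalues has a conjugate for which $\fe$ is a cyclic vector.

Next we define the {\it degenerate locus} $\fB\subset G$. For $n\ge4$, let $\sh_i$ run over the products of an $r\times r$ minor of $df_g(0)$ with an $n\times n$ minor of $\Gr(g)$. These cut out the complement of $G^\circ$. We let $\fB$ be defined by the vanishing of all coefficients of the polynomials $x\mapsto \sh_i(gu(x))$.

For $n\le3$, we have $G(\Q)=\SL_2(K)$, where $K$ is $\Q$ or imaginary quadratic. We take $u$ upper triangular and $\bar u$ lower triangular, and write $(\sa,\sC)$ for the first column of $g$. In this case, $\fB$ is defined by the vanishing of the polynomial $z\mapsto N_{K/\Q}(\sC z+\sa^2-1)$.

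Choose $W_0$ so large that all of our fixed data have good reduction at primes $p>W_0$. In particular, $p$ is odd, the $\mu_\tau$ are units, $\Lambda\subset G(\Z_p)$, the group $\widehat\Ga$ contains $G(\Z_p)$, and $\cV_p=\Z_p\fe\oplus L_p\oplus\Z_p\fe'$ is self-dual. We will enlarge $W_0$ finitely many times.

\subsection{Reduction to a Small Adelic Box}\

For $\bt=(t,s)$, write $\bt_X=(t/X,s/\sqrt X)$. Let $P^\infty_\bt=P_{\mathbf 0}-P_\bt$, so that $P_\bt=P_{\mathbf 0}-XP^\infty_{\bt_X}$. Let $\Omega$ be the set of $\bt$ for which $P_\bt^\infty$ has degree $r-1$, leading coefficient in $(0,1)$, and $r-1$ distinct roots in $(-2,2)$. This set is open and bounded, and it is nonempty because $-\mu_\tau$ has the sign of $\dot\Phi(\tau)$, by \eqref{eq:Ptau}. The rescaled regions $\{\bt_X:\bt\in\Omega_X\}$ are uniformly bounded. By continuity of roots, they converge to $\Omega$ locally uniformly away from a hypersurface. So each residue class modulo $M$ has
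\begin{equation}\label{eq:volume}
(\vol\Omega+o(1))M^{-r}X^{d/2}
\end{equation}
points in $\Omega_X$.

\begin{prop}\label{prop:box}
Each $\bt^0\in\Omega$ has a neighborhood $\cN$, relatively compact in $\Omega$, with the following property. Let $W$ be sufficiently large and let $S$ be the set of primes up to $W$. Let $g\in\widehat\Ga$ have $g_p\in G^\flat$ for all $p\in S$, and let $M$ be a sufficiently high power of $\prod_{p\in S}p$. Then for each smooth $\psi\ge0$ supported in $\cN$,
$$
\sum_{\substack{\bt\in\chi(\Ga)\\ \bt\equiv\chi(g)\ (M)}}\psi(\bt_X)^2\ \ge\ \big(1-CW^{-1/2}-o(1)\big)\,\|\psi\|_2^2\,M^{-r}X^{d/2}.
$$
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main2} and \ref{thm:main1}, assuming Proposition \ref{prop:box}]
Let $\lambda$ be the Haar measure of the compact set $\chi(\widehat\Ga)\subset\widehat\Z^r$. By \eqref{eq:volume}, there are at most $(\lambda\vol\Omega+o(1))X^{d/2}$ admissible points in $\Omega_X$.

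Let $\lambda_S\ge\lambda$ be the measure of the projection of $\chi(\widehat\Ga)$ to $\Z_S^r=\prod_{p\in S}\Z_p^r$. It is positive, since $\widehat\Ga$ is open and $\chi$ is dominant. Away from a hypersurface, the fibers of $\chi$ are smooth and meet $G^\flat$ in a dense set. As $\widehat\Ga$ is open, almost every point of the projection therefore comes from some $g$ as in the proposition. Residue classes modulo powers of $\prod_{p\in S}p$ are nested or disjoint. So the proposition applies to a finite disjoint family of classes whose total measure is at least $(1-\vep)\lambda_S$.

Now cover a compact set $\Omega'\subset\Omega$ by finitely many neighborhoods $\cN$, use a partition of unity, and take $W$ large. This gives
$$
\liminf_{X\to\infty} X^{-d/2}\,\#(\chi(\Ga)\cap\Omega_X)\ \ge\ (1-\vep)^2\lambda_S\vol\Omega'.
$$
Hence $\lambda>0$, and Theorem \ref{thm:main2} follows with $\kappa'=\lambda\vol\Omega$.

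The polynomial $P_\bt$ determines $\bt$ up to the $2^b$ sign changes of $s$, and these preserve $\Omega$. Apply the same argument to the union of the images of $\chi(\Ga)$ under these sign changes. We find that the number of polynomials $P_\g$ with $\g\in\Ga$ and $\chi(\g)\in\Omega_X$ is asymptotic to $\kappa X^{d/2}$, where $\kappa>0$ depends only on $\widehat\Ga$. The same holds for $\Ga^c$, which lies between $\Ga$ and $\widehat\Ga$.

Finally, if $P_\g$ is irreducible, then it determines and is determined by its large root, hence by the length of $\g$. If it is reducible, then it has a monic integral factor with all roots in $[-2,2]$. There are finitely many possible factors, so $\chi(\g)$ lies on one of finitely many hypersurfaces. These contribute $o(X^{d/2})$. Since $X\sim e^\ell$, Theorem \ref{thm:main1} follows.
\end{proof}

\subsection{Setup of the Circle Method}\label{sec:setup}\

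The rest of the paper proves Proposition \ref{prop:box}. We first make some local choices.

{\bf The real place.} For $n\ge4$, consider the open set of rotation parts $k$ with distinct eigenvalues such that the roots of $\Phi$ strictly interlace those of $P^\infty_{\bt^0}$. Let $\cO$ be a nonempty, relatively compact open subset of it. For $n\le3$, let $\cO$ consist of all rotation parts. If $\cN$ is small and $X$ is large, then $-P_\bt(\tau)/\dot\Phi(\tau)>0$ whenever $k\in\cO$, $\phi(\tau)=0$, and $\bt_X\in\cN$.

On a plane, the map $x\mapsto|x|^2$ pushes Lebesgue measure to a constant density on $\R_{>0}$. Moreover, $(t,s)\mapsto((P_\bt(\tau))_{\phi(\tau)=0},s)$ has constant Jacobian. Normalize Lebesgue measure so that $L$ has covolume one. By \eqref{eq:Ptau}, if $k(\g)\in\cO$, then its push-forward by $f_\g$ has a {\it constant} density
\begin{equation}\label{eq:kappa}
\kappa_\g\asymp c(\g)^{-d/2}
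\end{equation}
on the region $\bt_X\in\cN$.

{\bf The primes in $S$.} By the $p$-adic implicit function theorem, there is a power $M_1$ of $\prod_{p\in S}p$ such that the following hold for all $\g$ sufficiently close to $g$ at $S$.
\begin{itemize}
\item The map $f_\g$ pushes Haar measure on $M_1L\otimes\Z_S$ to Haar measure on a fixed coset $\chi(g)+H_0$, where $H_0$ is an open subgroup of $\Z_S^r$.
\item On $\g u(M_1L\otimes\Z_S)$, the functions $c$ and $\det\Gr$ have the same valuations at $S$ as they do at $g$.
\end{itemize}
We take any $M$ with $M\Z_S^r\subset H_0$.

{\bf An auxiliary prime.} For $n\ge4$, fix a prime $p_*>W$. There is an element $g_*\in G(\F_{p_*})$ with $D(g_*)\ne0$ and $\phi_{g_*}$ irreducible. To see this, give $\F_{p_*^{2m}}$ the trace of its norm form to $\F_{p_*^m}$. Since $2m<d$, this quadratic space embeds in $L/p_*L$. Let $k$ act on it by an element of order $p_*^m+1$, and on its complement by a reflection. Then choose $c$ so that $g_{c,k}$ has trivial spinor norm.

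\medskip
We now construct the ensemble. Choose $g_0\in\Ga$ very close to $g$ at $S$, and congruent to $g_*$ modulo $p_*$. Let $M_2$ be a high power of $p_*\prod_{p\in S}p$. (For $n\le3$, omit all reference to $p_*$.) Then every product of elements of $u(M_2L)$ and $\bar u(M_2L)$, followed by $g_0$, satisfies the same local conditions as $g_0$.

Let $\bD$ be the open unit ball in $V_0\otimes\R$, and $\bD^c$ its complement in $\partial\bH^n$. For $M_2$ large, the sets $u(y)\bD$ with $y\in M_2L$ are pairwise disjoint, and so are the sets $\bar u(y)\bD^c$. Hence the elements
\begin{equation}\label{eq:letters}
\bar u(y)u(y'),\qquad y,y'\in M_2L\setminus\{0\},
\end{equation}
map $\bD$ to pairwise disjoint subsets of $\bD$. Multiplying $g_0$ on the left by one of them, we may assume that $g_0\infty\in\bD$.

The operator norm of \eqref{eq:letters} on $V\otimes\R$ is $\ll|y|^2|y'|^2$. So the number of these elements with norm at most $B$ is $\gg B^{d/2}\log B$; this logarithm is the mechanism behind \cite{Beardon}. Fix $B$ so large that they form a set $\cG$ with $|\cG|\ge2B^{d/2}$.

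Let $j\ge d+1$ be a large integer, to be fixed after Lemma \ref{lem:escape}. Let $\eta>0$ be small in terms of $j$ and $n$. Put $Y=\lfloor X^\eta\rfloor$, let $J$ be maximal with $B^J\le Y^{1/2}$, and set $T=Y^{4j}B^J$. Define
\begin{equation}\label{eq:F0}
\sF_0:=\big\{\bar u(y_1)u(y_2)\cdots\bar u(y_{2j-1})u(y_{2j})\,\sigma g_0\ :\ \sigma\in\cG^J\big\}.
\end{equation}
Here the coordinates of each $y_i/M_2$, in a fixed basis of $L$, run over the nonzero integers in $[-Y,Y]$. We call these coordinates the {\it digits}. By ping-pong,
\begin{equation}\label{eq:distinct}
\text{distinct words $\g$ in \eqref{eq:F0} give distinct points $\g\infty\in\bD$.}
\end{equation}
Every $\g\in\sF_0$ has norm $\ll T$ and satisfies $1\ll c(\g)\ll T$, while
\begin{equation}\label{eq:excess}
|\sF_0|\ge2^J\,T^{d/2}.
\end{equation}
The excess $2^J$ is at least a fixed positive power of $X$, so it beats any loss of $X^\vep$. Our ensemble is
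$$
\sF:=\{\g\in\sF_0:\ k(\g)\in\cO,\text{ and }\g\bmod p\notin\fB\text{ for all primes }p\nmid M_2\}.
$$

To each $\g\in\sF$ we attach a weight $w_\g$ on $L$, which is a product of local probability densities:
\begin{itemize}
\item at $S$, the normalized indicator of $\{x\in M_1L\otimes\Z_S: f_\g(x)\equiv\chi(g)\ (M)\}$;
\item if $n\ge4$, $p\notin S$ and $p\mid D(\g)$, the normalized indicator of the set of $x\in L_p$ with $\g u(x)\bmod p\in G^\circ$;
\item at all other primes, the constant $1$.
\end{itemize}
The second set has measure at least $1-C/p\ge\frac12$, because $\g\bmod p\notin\fB$. So $w_\g\ll X^\vep$, and $w_\g$ has mean one and period $T^{O(1)}$. The representation function is
$$
\cR(\bt):=\frac1{|\sF|}\sum_{\g\in\sF}\cR_\g(\bt),\qquad\text{where}\qquad
\cR_\g(\bt):=\frac1{\kappa_\g}\sum_{\substack{x\in L\\ f_\g(x)=\bt}}w_\g(x).
$$
It is supported on those $\bt\in\chi(\Ga)$ with $\bt\equiv\chi(g)\ (M)$.

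We say that a function is {\it smooth at scale $\sqrt X$} if it is supported in a ball of radius $T^{O(1)}\sqrt X$ and its derivatives of order $i\ge0$ are $\ll_i(T^{O(1)}/\sqrt X)^i$. By \eqref{eq:Ptau}, the function $x\mapsto\psi(f_\g(x)_X)$ is of this kind. Replacing the sum over each residue class of $x$ by an integral gives
$$
\sum_\bt\psi(\bt_X)^2\cR_\g(\bt)=(\|\psi\|_2^2+o(1))X^{d/2},
$$
uniformly in $\g\in\sF$. By Cauchy--Schwarz, Proposition \ref{prop:box} will follow from
\begin{equation}\label{eq:goal}
\frac1{|\sF|^2}\sum_{\g,\g'\in\sF}\cI(\g,\g')\ \le\ \big(1+CW^{-1/2}+o(1)\big)\,\|\psi\|_2^2\,M^rX^{d/2},
\end{equation}
where $\cI(\g,\g'):=\sum_\bt\psi(\bt_X)^2\cR_\g(\bt)\cR_{\g'}(\bt)$.

For $n\ge4$, we detect equality of the $t$-coordinates by additive characters. Thus $\cI(\g,\g')=\int_{[0,1]^m}\cS(\alpha)\,d\alpha$, where
$$
\cS(\alpha):=\sum_{s\in\Z^b}\ \sum_{t,t'\in\Z^m}\psi((t,s)_X)\psi((t',s)_X)\,\cR_\g(t,s)\cR_{\g'}(t',s)\,e(\alpha\cdot(t-t')).
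$$
Set
$$
Q=X^{1/(8m+12)},\qquad Q_1=Q^{1/(8m)}.
$$
The major arcs $\fM$ consist of those $\alpha$ within $Q/X$ of a rational point with denominator at most $Q$. The minor arcs $\fm$ are the rest. We take $\eta$ so small that each factor $T^{O(1)}$ below is at most $Q_1^{1/4}$.

\section{Major Arc Technical Estimates}\label{sec:majTech}

\subsection{Escape from Subvarieties}\

Write $\bP$ for the uniform probability on $\sF_0$, or on $\sF_0\times\sF_0$. The following lemma takes the place of expansion. It combines the escape argument of Eskin--Mozes--Oh \cite{EMO} with Ekedahl's sieve \cite{Ekedahl}.

\begin{lem}\label{lem:escape}
Let $Z$ be a closed subscheme of $G$ (or of $G\times G$), given by fixed equations over $\Q$, of codimension at least $a\in\{1,2\}$. Let $j$ and $W_0$ be large in terms of $Z$, and let $\g$ be a random element of $\sF_0$ (or of $\sF_0\times\sF_0$).
\begin{enumerate}
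\item We have $\bP(\g\in Z(\Q))\ll1/Y$.
\item For $p\nmid M_2$ and any fixed choice of the words $\sigma$, the condition $\g\bmod p\in Z$ confines the vector of digits to a proportion at most $Cp^{-a}$ of the classes modulo $p$.
\item If $a=2$, then $\bP(\g\bmod p\in Z\text{ for some }p>Y)\ll1/Y$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix the words $\sigma$. We may write $\g=\g_0$ and $\g_{i-1}=u_i(M_2z_i)\g_i$, where the $z_i$ are the digits and $\g_i$ depends only on $z_{i+1},z_{i+2},\dots$. Here $u_1,u_2,\dots$ is a periodic sequence of one-parameter unipotent subgroups which together generate the ambient group. (For $G\times G$, interleave the two factors.)

Set $Z_0=Z$, and let $Z_i=\{g:u_i(z)g\in Z_{i-1}\text{ identically in }z\}$. This is a decreasing sequence of closed sets over $\overline\Q$, so it stabilizes. Its limit is a proper subset invariant under every $u_i$, and hence is empty. So $Z_{i_0}$ is empty for some $i_0$, and remains so modulo all $p>W_0$.

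Suppose that $\g\bmod p\in Z$. Then for some $i\le i_0$ we have
\begin{equation}\label{eq:step}
\g_{i-1}\bmod p\in Z_{i-1},\qquad \g_i\bmod p\notin Z_i.
\end{equation}
Given $\g_i$, this makes $z_i$ a root modulo $p$ of a nonzero polynomial of degree at most $C$. This proves (2) for $a=1$. The same argument over $\Q$ proves (1).

Now let $a=2$. The translates of $Z_{i-1}$ by $u_i$ sweep out a set of codimension at least one, so they lie in a hypersurface $\{\sh=0\}$. The same is true modulo $p>W_0$. Thus \eqref{eq:step} also forces $p\mid\sh(\g_i)$. Applying the case $a=1$ to this hypersurface and to $\g_i$ gains a second factor $C/p$, which proves (2).

For (3), we discard the event $\sh(\g_i)=0$, as in (1). The remaining values of $\sh(\g_i)$ have height $Y^{O(j)}$, and so have $O(1)$ prime factors exceeding $Y$. For each of these, \eqref{eq:step} allows $O(1)$ values of $z_i$.
\end{proof}

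We fix $j$ so that the lemma applies to $\fB$ and, for $n\geq4$, to the subschemes
$$
\{D(g)=D(g')=0\}\qquad\text{and}\qquad\{D(g)D(g')\Res(g,g')=0\}
$$
of $G\times G$. Note that a digit lies in a given class modulo $q\le Y$ with probability at most $2/q$. So for distinct primes with product at most $Y$, the proportions in (2) multiply to give a bound for the joint probability, up to one further factor $C$.

\subsection{The Degenerate Locus}\

\begin{lem}\label{lem:codim}
The locus $\fB$ has codimension at least two in $G$.
\end{lem}

\begin{proof}
We work over $\mathbb C$. For $n\le3$, the locus $\fB$ is given by $\sC=0$, $\sa=\pm1$ in one of the $\SL_2$ factors, and the claim is clear.

Let $n\ge4$, and suppose that $\fB$ has an irreducible component $Z$ of codimension one. It is invariant under right translation by the image $U$ of $u$. It cannot also be invariant under conjugation, as the conjugates of $U$ generate $G$. So $Z$ is not contained in any proper closed conjugation-invariant subset of $G$. It follows that a generic $g\in Z$ has $n+1$ distinct eigenvalues on $V$, and that $d\chi$ has rank $r$ at $g$.

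For such $g$, decompose $\fe=\sum_\lambda\fe_\lambda$ into eigenvectors. The vanishing of two given components defines a subspace of dimension $n-1$. This is not totally isotropic, because $n\ge4$. So it cuts out a subset of codimension two in the quadric of isotropic lines, on which $G$ acts transitively. In each conjugacy class, the elements for which two components of $\fe$ vanish therefore have codimension two. We conclude that, for generic $g\in Z$, at most one $\fe_\lambda$ vanishes.

We claim that $f_g$ is then a submersion at $0$. Identify the cotangent space at $g$ with the Lie algebra, by left translation and the Killing form. The components of $d\chi$ are fixed by $\operatorname{Ad}(g)$, so they form a basis of the Cartan subalgebra $\mathfrak t$ centralizing $g$. The orthogonal complement of $\operatorname{Lie}U$ is the stabilizer of the line $\mathbb C\fe$. So we must show that no nonzero $H\in\mathfrak t$ has $\fe$ as an eigenvector. The eigenvalues of $g$ other than $1$ form $r\ge2$ pairs $\lambda^{\pm1}$, and $H$ acts on the two lines of a pair by opposite scalars. In some pair, both components of $\fe$ are nonzero, which forces $H\fe=0$. In every pair, at least one component is nonzero, which then forces $H=0$.

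Thus $f_g$ is dominant. Put $\pi_\lambda=\ip{\fe_\lambda,\fe_{1/\lambda}}$. The polynomial
$$
\det(z-g)\ip{(z-g)^{-1}\fe,\fe}=\det(z-g)\sum_\lambda\frac{\pi_\lambda}{z-\lambda}
$$
is nonzero. By \eqref{eq:resolvent} and continuity, it is unchanged when $g$ is replaced by $gu(x)$. By dominance, for generic $x$ the element $gu(x)$ has distinct eigenvalues, and those other than $1$ are not roots of this polynomial. For this element, then, $\pi_\lambda\neq0$ for all $\lambda\ne1$. Its Gram matrix has entries $\sum_\lambda\lambda^{i-i'}\pi_\lambda$, so has rank at least $2r\ge n$. Hence $gu(x)\in G^\circ$ for generic $x$, contradicting $g\in\fB$.
\end{proof}

\begin{lem}\label{lem:size}
For $W$ and then $X$ sufficiently large, $|\sF|\ge|\sF_0|/C$.
\end{lem}

\begin{proof}
Let $\varrho(x)$ be the reflection of $V_0$ in $x^\perp$. A direct computation gives $k(g_{1,1}u(x)g_{1,1})=\varrho(x)$, and hence
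$$
k(g_1u(y)g_2)=k(g_1)\,\varrho\big(x_2(g_1)+y+g_2\infty\big)\,k(g_2).
$$
With probability $1-o(1)$, all $|y_i|$ in \eqref{eq:F0} exceed $\sqrt Y$. Write $\bar u=huh^{-1}$ and apply the formula repeatedly, starting from the right. The points $g_2\infty$ that occur stay bounded, so
$$
k(\g)=k(h)\varrho(y_1)k(h^{-1})\varrho(y_2)\cdots k(h^{-1})\varrho(y_{2j})\cdot k(\sigma g_0)+o(1).
$$
As $Y\to\infty$, the product preceding $k(\sigma g_0)$ converges in law to a measure independent of $W$. Its support is all of $\SO(V_0\otimes\R)$, since every rotation is a product of $2j$ reflections. By compactness, $\bP(k(\g)\in\cO)\ge1/C$ for large $X$.

On the other hand, Lemmas \ref{lem:escape} and \ref{lem:codim} show that $\g\bmod p\in\fB$ for some $p\nmid M_2$ with probability at most $C/W+o(1)$. Taking $W$ large gives the claim.
\end{proof}

\subsection{Local Factors}\

For the rest of this section, let $n\ge4$ and $\g,\g'\in\sF$. Push the local factor of $w_\g$ at $p$ forward by $f_\g$, and let $\rho=\rho_{\g,p}$ be the resulting probability density on $\Z_p^r$. Let $\rho'$ be the same for $\g'$. Write $\widehat\rho(\alpha,s)$, for $\alpha\in(\Q_p/\Z_p)^m$, for the Fourier transform in the $t$ variables alone. Define
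$$
\cA_p(\alpha):=\int_{\Z_p^b}\widehat\rho(\alpha,s)\overline{\widehat{\rho'}(\alpha,s)}\,ds,\qquad
\fS_p(\g,\g'):=\sum_\alpha|\cA_p(\alpha)|.
$$
At $S$, both densities are uniform on one class modulo $M$, so
\begin{equation}\label{eq:atS}
\prod_{p\in S}\fS_p=M^r.
\end{equation}

\begin{lem}\label{lem:local}
Let $p\notin S$, and put $\Delta=D(\g)D(\g')\Res(\g,\g')$. Then
$$
\fS_p\le\begin{cases}
1+Cp^{-3/2}&\text{if }p\nmid\Delta,\\
1+Cp^{-1/2}&\text{if }p\nmid D(\g)\text{ or }p\nmid D(\g'),\\
C&\text{always.}
\end{cases}
$$
\end{lem}

\begin{proof}
Both densities have mean one, so Cauchy--Schwarz and Parseval give
\begin{equation}\label{eq:CS}
\fS_p\le1+\|\rho-1\|_2\,\|\rho'-1\|_2.
\end{equation}

{\bf Bad primes.} Suppose that $p\mid D(\g)$. On the support of the weight, $f_\g$ is a submersion modulo $p$. So each fiber modulo $p$ is there a variety of dimension $d-r$ and bounded degree, with at most $Cp^{d-r}$ points. By Hensel's lemma, $\rho\le C$.

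{\bf Good primes.} Suppose that $p\nmid D(\g)$. Then $c$ is a unit and $\Phi$ is separable modulo $p$, so the decomposition leading to \eqref{eq:structure} holds over $\Z_p$. That is, $\Z_p[\theta]=\cO_F\otimes\Z_p$ is unramified, $\sq$ is unimodular, $A_\g$ is an isomorphism onto $\Z_p^m$, and $(\xi,s)$ are integral coordinates on $L_p$. Define $a\in F\otimes\Q_p$ by $\Tr(a\,\cdot)=\alpha\cdot A_\g(\cdot)$, and let $\fq$ be its denominator ideal. Evaluating the Gauss sum in $\xi$ gives
$$
\widehat\rho(\alpha,s)=\Theta(\alpha)\,e\Big(\sum_{\tau\in E}\alpha\cdot v_{\g,\tau}s_\tau^2\Big),\qquad|\Theta(\alpha)|=\frac1{N\fq}.
$$
At most $N\fq$ values of $\alpha$ have a given $\fq$. Hence $\|\rho-1\|_2^2=\sum_{\alpha\ne0}|\Theta(\alpha)|^2\le C/p$. With \eqref{eq:CS}, this proves the last two bounds.

Finally, suppose that $p\nmid\Delta$. Let $\mathfrak g(\alpha)=|\int_{\Z_p}e(\alpha\cdot v\,s^2)\,ds|$, so that $|\cA_p|\le|\Theta||\Theta'|\mathfrak g$. By \eqref{eq:upsilon}, we have $\alpha\cdot v=\Tr(a\upsilon)$, where $\upsilon$ is a unit at $p$. If $N\fq=p$, then $\Tr(a\upsilon)\notin\Z_p$, and so $\mathfrak g^2\le1/p$. The terms with $N\fq\ge p^2$ contribute at most $C/p^2$ to $\sum|\Theta|^2$. Therefore
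$$
\fS_p-1\le\Big(\sum_{\alpha\ne0}|\Theta'|^2\Big)^{1/2}\Big(\sum_{\alpha\ne0}|\Theta|^2\mathfrak g^2\Big)^{1/2}\le Cp^{-3/2}.\qedhere
$$
\end{proof}

\subsection{Average of the Singular Series}\

\begin{prop}\label{prop:avg}
We have
$$
\frac1{|\sF|^2}\sum_{\substack{\g,\g'\in\sF\\ \phi_\g\ne\phi_{\g'}}}\ \prod_{p\notin S}\fS_p(\g,\g')\ \le\ 1+CW^{-1/2}+o(1).
$$
\end{prop}

\begin{proof}
The polynomials $\phi_\g$ and $\phi_{\g'}$ are irreducible, thanks to $p_*$. So for the pairs in question, $\Delta$ is nonzero and of height $T^{O(1)}$. The prime $p_*$ does not divide $D(\g)$. By Lemma \ref{lem:local}, the product is at most
$$
(1+CW^{-1/2})\sum_{q_1,q_2}\frac{\dv(q_1q_2)^C}{q_1^{1/2}}\ \mathbf 1_{\{q_1\mid\Delta\}}\,\mathbf 1_{\{q_2\mid D(\g),\ q_2\mid D(\g')\}},
$$
where $q_1q_2$ is squarefree and coprime to $M_2$. The term $q_1=q_2=1$ gives the main term. For the others, we use Lemma \ref{lem:size} to extend the average to all pairs in $\sF_0\times\sF_0$ with $\Delta\ne0$, at the cost of a factor $C$.

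By the divisor bound, the whole sum is $\ll X^\vep$, and the terms with $q_1>Y^{1/4}$ contribute $\ll X^\vep Y^{-1/8}$. If a term with $q_2>Y^{1/4}$ occurs, then $D(\g)$ and $D(\g')$ share either a prime factor exceeding $Y^{1/8}$, or a squarefree divisor in $(Y^{1/8},Y^{1/4}]$ coprime to $M_2$. By Lemma \ref{lem:escape} with $a=2$, this has probability $\ll X^\vep Y^{-1/8}$. Both contributions are $o(1)$.

The remaining terms have $1<q_1q_2\le Y$. By Lemma \ref{lem:escape}(2), they contribute at most
$$
C\Big(\prod_{p>W}\big(1+Cp^{-3/2}+Cp^{-2}\big)-1\Big)\le CW^{-1/2}.\qedhere
$$
\end{proof}

\section{Minor Arc Technical Estimates}\label{sec:minTech}

In this section, $n\ge4$. We call rational data {\it controlled} if their numerators and denominators are $T^{O(1)}$. For $\g\in\sF$, a controlled multiple of $\theta$ generates an order of controlled discriminant. So $\cO_F$ has a basis with controlled coordinates in the powers of $\theta$. All of the data in \eqref{eq:structure} are controlled, as they come from $\g$ by linear algebra.

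\subsection{Theta Sums}\

We need Weyl's inequality over $F$, as in Siegel \cite{Siegel}, with polynomial dependence on the field. Give $F_\R=F\otimes\R\cong\R^m$ the sup norm. For $a,\beta\in F_\R$, put
$$
\nu_F(a):=\#\Big\{(\zeta,\zeta')\in\cO_F^2:\ |\zeta|\le\sqrt X,\ |a\zeta-\zeta'|\le\frac1{3\sqrt X}\Big\},\qquad
\cK(\beta):=\prod_{i=1}^m\min\Big(X,\frac1{X\beta_i^2}\Big).
$$
For $\fr\in F$, let $\fq_\fr$ be its denominator ideal. The next lemma also applies to $F=\Q$, with $m$ replaced by $1$.

\begin{lem}\label{lem:weyl}
Let $\lambda\in F^\times$ be controlled, let $l$ be any real linear form on $F_\R$, and let $\Upsilon$ be smooth at scale $\sqrt X$. Then
\begin{equation}\label{eq:weyl}
\Big|\sum_{\xi\in\cO_F}\Upsilon(\xi)\,e\big(\Tr(\lambda a\xi^2)+l(\xi)\big)\Big|^2\ll T^{O(1)}X^{m/2}\nu_F(a).
\end{equation}
Moreover, either $\nu_F(a)=1$, or there is an $\fr\in F$ with $N\fq_\fr\le X^{m/2}$ and
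\begin{equation}\label{eq:nu}
\nu_F(a)^2\ll1+\frac{\cK(a-\fr)}{(N\fq_\fr)^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $\fd$ be the different. Differencing and Poisson summation bound the left side of \eqref{eq:weyl} by
$$
T^{O(1)}X^{m/2}\sum_{\substack{\zeta\in\cO_F\\|\zeta|\le T^{O(1)}\sqrt X}}\ \sum_{\zeta'\in\fd^{-1}}\big(1+\sqrt X\,|2\lambda a\zeta-\zeta'|\big)^{-2m-1}.
$$
Multiplication by a controlled integer sends the pairs $(2\lambda\zeta,\zeta')$ injectively into $\cO_F^2$. Dilating a symmetric convex body in $\R^{2m}$ by $R\ge1$ multiplies the number of points of any lattice in it by $O(R^{2m})$. A dyadic decomposition now gives \eqref{eq:weyl}.

For any two pairs counted by $\nu_F(a)$, all conjugates of $\zeta_1\zeta_2'-\zeta_2\zeta_1'$ are less than one in absolute value, so this integer vanishes. Thus all nonzero pairs have the same ratio $\fr=\zeta'/\zeta$. They satisfy $\zeta\in\fq_\fr$, so that $N\fq_\fr\le X^{m/2}$, and
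$$
|\zeta_i|\le\min\Big(\sqrt X,\frac1{\sqrt X\,|a_i-\fr_i|}\Big)
$$
at the $i$-th real place. A box with sides parallel to the axes and volume less than $N\fq_\fr$ contains at most one point of $\fq_\fr$. Slicing our box into such boxes gives \eqref{eq:nu}.
\end{proof}

The next estimate shows that little of the mean square of $\nu_F$ on the minor arcs lies near a rational hyperplane.

\begin{lem}\label{lem:slab}
Define $a=a(\alpha)\in F_\R$ by $\Tr(a\,\cdot)=\alpha\cdot A_\g(\cdot)$. Let $v\in\Q^m$ be nonzero and controlled, and let
$$
\fm_v:=\{\alpha\in\fm:\ \|q\,\alpha\cdot v\|\le Q_1/X\text{ for some }1\le q\le Q_1\}.
$$
Then
$$
\int_{[0,1]^m}\nu_F(a)^2\,d\alpha\ll T^{O(1)}\qquad\text{and}\qquad\int_{\fm_v}\nu_F(a)^2\,d\alpha\ll T^{O(1)}Q_1^{-1}.
$$
\end{lem}

\begin{proof}
We bound $\nu_F^2$ by summing the second term of \eqref{eq:nu} over all possible $\fr$. The image of $[0,1]^m$ covers $F_\R/\cO_F$ at most $T^{O(1)}$ times, with Jacobian between $T^{-O(1)}$ and $T^{O(1)}$. We use the estimates
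$$
\int\cK\ll1,\qquad\int_{|\beta|>R/X}\cK\ll\frac1R,\qquad\sum_{N\fq\le X^{m/2}}\frac1{N\fq}\ll(\log X)^m\ll T,
$$
which are uniform in $F$. At most $N\fq$ classes $\fr\in F/\cO_F$ have denominator $\fq$, so the first bound follows.

For the second, the term $1$ in \eqref{eq:nu} contributes the measure of $\fm_v$, which is $\ll T^{O(1)}Q_1^2/X$. The terms with $|a-\fr|>Q^{1/2}/X$ contribute $\ll T^{O(1)}Q^{-1/2}$. So suppose that $|a-\fr|\le Q^{1/2}/X$. Then $\alpha$ is within $T^{O(1)}Q^{1/2}/X$ of a rational point with denominator at most $T^{O(1)}N\fq_\fr$. Since $\alpha\in\fm$, we must have $N\fq_\fr>Q^{1/2}$.

Let $\upsilon_1\in\cO_F\setminus\{0\}$ be a controlled integer multiple of $A_\g^{-1}v$. The condition $\alpha\in\fm_v$ gives
\begin{equation}\label{eq:slab}
\|\Tr(q\upsilon_1\fr)\|\ll T^{O(1)}Q_1Q^{1/2}/X\le X^{-1/2}
\end{equation}
for some $q\le Q_1$. Fix $q$ and $\fq$. The map $\fr\mapsto\Tr(q\upsilon_1\fr)$ is a homomorphism $\fq^{-1}/\cO_F\to\R/\Z$. Let $o$ be the order of its image. Then $\fq$ divides $oq\upsilon_1\fd$, and so
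$$
o\ \ge\ \frac{(N\fq)^{1/m}}{T^{O(1)}Q_1}\ \ge\ \frac{Q_1^3}{T^{O(1)}}.
$$
The proportion of $\fr\in\fq^{-1}/\cO_F$ satisfying \eqref{eq:slab} is $\ll 1/o+X^{-1/2}$. Summing over $q$ and $\fq$, these terms contribute $\ll T^{O(1)}Q_1^{-2}$.
\end{proof}

\subsection{Counting Lattices}\

The following lemma will handle the pairs for which $v$ vanishes.

\begin{lem}\label{lem:lattices}
Let $\g\in\sF$, and suppose that $\bt_X\in\cN$ and $\cR_\g(\bt)\ne0$. The number of pairs $(\g',x')\in\sF\times L$ with
$$
\phi_{\g'}=\phi_\g,\qquad f_{\g'}(x')=\bt,\qquad w_{\g'}(x')\ne0
$$
is $\ll X^\vep$.
\end{lem}

\begin{proof}
Fix $x$ with $f_\g(x)=\bt$ and $w_\g(x)\neq0$. In this proof, write $g=\g u(x)$ and $g'=\g'u(x')$, and view these as isometries of $V$. They have the same characteristic polynomial. By \eqref{eq:resolvent},
$$
\Gr(g')=\frac{c(\g')}{c(\g)}\Gr(g).
$$
At each $p\notin S$, the matrix $\Gr(g)$ is integral and nonzero modulo $p$: either its entry $-c(\g)$ is a unit, or $p\mid D(\g)$ and $g\bmod p\in G^\circ$. The same holds for $g'$. At $p\in S$, the numbers $c(\g)$ and $c(\g')$ have the same valuation. As both are positive, they are equal.

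So $\Gr(g')=\Gr(g)$, and this matrix is invertible by the conditions at $S$. Hence there is a rational isometry $\iota$ with $\iota\fe=\fe$ and $\iota g'\iota^{-1}=g$. The lattice $\iota\cV$ is $g$-stable. It contains $\cU:=\Z[g]\fe$, with index $N_0=[\cV:\cU]\ll X^{O(1)}$ independent of $g'$. We count the possibilities for $\iota\cV$ one prime at a time.

If $p\in S$, then the valuation of $N_0$ is fixed, and there are $O(1)$ possibilities.

If $p\notin S$ and $p\mid D(\g)$, then $\iota\cV_p$ is self-dual, so it lies between $\cU_p$ and its dual. The matrix $\Gr(g)$ has corank at most one modulo $p$. So the quotient of the dual by $\cU_p$ is cyclic, and there is only one possibility.

If $p\notin S$ and $p\nmid D(\g)$, conjugate by $u(x_1)$ so that $g$ acts by \eqref{eq:gacts}. As $c$ is a unit, the lattice contains $\fe'$, and so it splits as $\Z_p\fe\oplus L'\oplus\Z_p\fe'$. By \eqref{eq:gacts}, $L'$ is a $\Z_p[k]$-module containing $\tilde x$, while $\cU_p$ corresponds to $L'=\Z_p[k]\tilde x$. Since $\det(z-k)$ is separable modulo $p$, the ring $\Z_p[k]$ is a product of at most $d$ discrete valuation rings. So there are at most $(1+\operatorname{ord}_pN_0)^d$ possibilities.

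In all, there are $\ll\dv(N_0)^d\ll X^\vep$ lattices. Two elements $g'$ giving the same lattice are conjugate by an isometry that preserves $\cV$ and fixes $\fe$. These isometries form a group containing $u(L)$ with finite index. Conjugation by $u(y)$ translates the point $g'\infty=\g'\infty$ by $y$, and this point must stay in $\bD$. So each lattice comes from $O(1)$ elements $g'$. Finally, $g'$ determines $(\g',x')$ by \eqref{eq:distinct}.
\end{proof}

\section{Major Arc Analysis}\label{sec:major}

\begin{thm}\label{thm:major}
Let $n\ge4$. Uniformly for $\g,\g'\in\sF$,
$$
\Big|\int_\fM\cS(\alpha)\,d\alpha\Big|\ \le\ \Big(\|\psi\|_2^2\,M^r\prod_{p\notin S}\fS_p(\g,\g')+o(1)\Big)X^{d/2}.
$$
\end{thm}

\begin{proof}
The quantity $\kappa_\g\kappa_{\g'}\cS(\alpha)$ is a sum over the pairs $(x,x')\in L\times L$ for which $f_\g(x)$ and $f_{\g'}(x')$ have the same $s$-coordinates. This condition defines a controlled affine subspace of dimension $2d-b$.

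Write $\alpha=\alpha_0+\beta$, where $\alpha_0$ has denominator at most $Q$ and $|\beta|\le Q/X$. The factor $w_\g(x)w_{\g'}(x')e(\alpha_0\cdot(t-t'))$ has period at most $T^{O(1)}Q$. The remaining factor is supported in a ball of radius $T^{O(1)}\sqrt X$, and has gradient $\ll T^{O(1)}Q/\sqrt X$. We replace the sum over each residue class by an integral. For a system of linear equations, the resulting main term is the product of its real and $p$-adic densities, as one sees from the Smith normal form. By \eqref{eq:kappa} and the definition of $\cA_p$, we obtain
$$
\cS(\alpha_0+\beta)=\cJ(\beta)\prod_p\cA_p(\alpha_0)+O\big(T^{O(1)}Q^2X^{(2d-b-1)/2}\big),
$$
where
$$
\cJ(\beta):=\int_{\R^b}\Big|\int_{\R^m}\psi((t,s)_X)\,e(\beta\cdot t)\,dt\Big|^2ds.
$$

The major arcs have measure $\ll Q^{2m+1}X^{-m}$, so the error term contributes
$$
\ll T^{O(1)}Q^{2m+3}X^{(d-1)/2}=T^{O(1)}X^{d/2-1/4}.
$$
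In the main term, $\cJ\ge0$, and $\int_{\R^m}\cJ=\|\psi\|_2^2X^{d/2}$ by Plancherel. Also,
$$
\sum_{\alpha_0\in(\Q/\Z)^m}\prod_p|\cA_p(\alpha_0)|=\prod_p\fS_p.
$$
The claim now follows from \eqref{eq:atS}.
\end{proof}

\section{Minor Arc Analysis}\label{sec:minor}

It remains to prove \eqref{eq:goal}. There are three cases.

\subsection{Case I: $n\ge4$ and $\phi_\g\neq\phi_{\g'}$}\

\begin{prop}\label{prop:minor}
If $\g,\g'\in\sF$ and $\phi_\g\ne\phi_{\g'}$, then
$$
\int_\fm|\cS(\alpha)|\,d\alpha\ll T^{O(1)}Q_1^{-1/2}X^{d/2}=o(X^{d/2}).
$$
\end{prop}

\begin{proof}
Let $F'=F_{\g'}$, and let $a'=a'(\alpha)$ be defined as in Lemma \ref{lem:slab}, with $\g'$ in place of $\g$. Diagonalize the binary forms of $\g$ and $\g'$ by controlled changes of variables over $F$ and $F'$. The affine subspace over which $\cS$ is summed then has coordinates
$$
(\xi_1,\xi_2,\xi_1',\xi_2',s)\in F^2\times F'^2\times\Q^b.
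$$
The range of summation is a union of $T^{O(1)}$ cosets of a controlled multiple of $\cO_F^2\times\cO_{F'}^2\times\Z^b$, on each of which $w_\g w_{\g'}$ is constant. By \eqref{eq:structure}, the phase on such a coset is an affine function plus a sum of separate quadratic terms in the $4+b$ variables. The coefficient of $s_{-2}^2$ is a controlled multiple of $\alpha\cdot v$, and $v\ne0$ by \eqref{eq:upsilon}.

We separate the variables in the smooth weight by inserting a product of cutoffs and expanding the weight in a Fourier series. This costs a factor $T^{O(1)}$, and alters only the linear part of the phase. Now apply \eqref{eq:weyl} to the four $\xi$ variables and to $s_{-2}$, and sum trivially over $s_2$ if it is present. This gives
$$
|\cS(\alpha)|\ll T^{O(1)}X^{d/2}\,\nu_F(a)\,\nu_{F'}(a')\left(\frac{\nu_\Q(\alpha\cdot v)}{\sqrt X}\right)^{1/2}.
$$
The last factor is always $\ll1$. By \eqref{eq:nu} over $\Q$, it is $\ll Q_1^{-1/2}$ on $\fm\setminus\fm_v$. We apply Cauchy--Schwarz on $\fm\setminus\fm_v$ and on $\fm_v$ separately. The two bounds in Lemma \ref{lem:slab} then give the claim.
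\end{proof}

By Theorem \ref{thm:major} and Propositions \ref{prop:minor} and \ref{prop:avg}, the pairs with $\phi_\g\ne\phi_{\g'}$ contribute no more than the right side of \eqref{eq:goal}.

\subsection{Case II: $n\ge4$ and $\phi_\g=\phi_{\g'}$}\

Here we do not dissect the torus. We have $w_{\g'}/\kappa_{\g'}\ll X^\vep T^{d/2}$ by \eqref{eq:kappa}. So Lemma \ref{lem:lattices} gives
$$
\frac1{|\sF|^2}\sum_{\phi_\g=\phi_{\g'}}\cI(\g,\g')\ \ll\ \frac{X^{\vep}T^{d/2}}{|\sF|}\sum_\bt\psi(\bt_X)^2\cR(\bt)\ \ll\ 2^{-J}X^{d/2+\vep},
$$
where we used Lemma \ref{lem:size} and \eqref{eq:excess}. This is $o(X^{d/2})$, which completes the proof of \eqref{eq:goal} for $n\ge4$.

\subsection{Case III: $n\le3$}\

We use the notation of \S\ref{sec:generic}. Here $m=0$ and $[K:\Q]=d$. Up to fixed $\Q$-linear identifications, which are integral outside $S$, we have
$$
u(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\qquad\bar u(x)=\begin{pmatrix}1&0\\\lambda x&1\end{pmatrix},\qquad f_\g(x)=\tr\g+\sC x,
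$$
where $\lambda$ is a unit outside $S$. All ideals below are coprime to $S$.

The function $\cR_\g$ is the normalized indicator function of a coset of a lattice, and has period $T^{O(1)}$. Let $\fq$ be the part of $\gcd(\sC,\sC')$ coprime to $S$. The Chinese Remainder Theorem gives
$$
\cI(\g,\g')=\Big(\|\psi\|_2^2\,M^r\,N\fq\cdot\mathbf 1_{\{\tr\g\equiv\tr\g'\ (\fq)\}}+o(1)\Big)X^{d/2}.
$$
The congruence says that $(\sa'-\sa)(\sa'-\sa^{-1})\equiv0\ (\fq)$. Since $\g\in\sF$ avoids $\fB$, the number $\sa-\sa^{-1}$ is a unit modulo $\fq$. So $\g$ leaves at most $\dv(\fq)$ possibilities for $\sa'$ modulo $\fq$. Put
$$
\pi(\fq):=\max_{\sa_0}\ \bP\big((\sa,\sC)\equiv(\sa_0,0)\ (\fq)\big).
$$
By Lemma \ref{lem:size}, it is enough to prove that
\begin{equation}\label{eq:lowdim}
\sum_{\fq\ne(1)}N\fq\,\dv(\fq)\,\pi(\fq)\,\bP(\fq\mid\sC)\ \le\ CW^{-1/2}+o(1).
\end{equation}

{\bf Case $N\fq\le Y$:} Each $y_i$ lies in a given class modulo $\fq$ with probability at most $C/N\fq$. Applying $\bar u(y_i)$ to a unimodular column therefore makes its lower entry divisible by a given $\fq'\mid\fq$ with probability at most $C/N\fq'$. In particular, $\bP(\fq\mid\sC)\le C/N\fq$.

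Now build the first column of $\g$ from the right, and let $\sC_3$ be its lower entry just after applying $\bar u(y_3)$. By what we have just said, $N\gcd(\sC_3,\fq)$ has mean at most $C\dv(\fq)$. Next, $u(y_2)$ produces $\sa\equiv\sa_0$ with conditional probability at most $C\,N\gcd(\sC_3,\fq)/N\fq$. Lastly, $\bar u(y_1)$ produces $\sC\equiv0$ with conditional probability at most $C/N\fq$. Thus $\pi(\fq)\le C\dv(\fq)(N\fq)^{-2}$, and these terms contribute to \eqref{eq:lowdim} at most
$$
C\sum_{N\fq>W}\frac{\dv(\fq)^2}{(N\fq)^2}\le CW^{-1/2}.
$$

{\bf Case $N\fq>Y$:} Since $\sC\ne0$, only ideals with $N\fq\ll T^{d/2}$ contribute. So we may write
$$
(N\fq)^{1/d}\asymp B^{J/2}Y^iY_1,\qquad\text{with }0\le i<2j\text{ and }1\le Y_1\le Y.
$$
The first column of $\sigma g_0$ has length $\ll B^{J/2}$, because norms on $V$ are comparable to squares of norms in $\SL_2$. Fix $y_1,\dots,y_{2j-i-1}$, and confine $y_{2j-i}$ to one of $O((Y/Y_1)^d)$ boxes of side $Y_1$. Multiply $\g$ on the left by the inverses of the fixed factors, and by the inverse of the factor given by one lattice point of the box. The resulting first columns have length $\ll(N\fq)^{1/d}$ and bounded denominators. The condition $(\sa,\sC)\equiv(\sa_0,0)$ puts them in a single class modulo $\fq$, so there are $O(1)$ of them. Each determines $\g$, by \eqref{eq:distinct}.

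The number of $\g\in\sF_0$ satisfying the condition is therefore
$$
\ll Y^{d(2j-i)}Y_1^{-d}\ll T^{d/2}/N\fq.
$$
By \eqref{eq:excess}, $\pi(\fq)\ll2^{-J}/N\fq$. So these terms contribute to \eqref{eq:lowdim} at most
$$
\ll2^{-J}\max_{\g\in\sF_0}\sum_{\fq\mid\sC}\dv(\fq)\ll2^{-J}X^\vep=o(1).
$$

This proves \eqref{eq:lowdim}. We have now established \eqref{eq:goal} in every dimension, and with it Proposition \ref{prop:box} and Theorems \ref{thm:main2} and \ref{thm:main1}. \qed

\end{document}
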